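# The mass dichotomy for the planar Patlak–Keller–Segel–Navier–Stokes system: self-similar spreading below 8π and blow-up above 8π

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the chemotaxis–fluid system of Gong and He on $\mathbb R^2$ without symmetry or smallness assumptions. If the mass is below $8\pi$, every solution with data in $L^1\times L^2$ satisfies scale-invariant bounds in all Sobolev norms. Its density converges to the self-similar Keller–Segel solution, and its kinetic energy tends to zero. In particular, the uniform boundedness conjectured by Gong and He holds. If the mass exceeds $8\pi$, every solution with finite logarithmic moment blows up in finite time, whatever the initial velocity in $L^2$.

## 1. Introduction

We consider
$$
\begin{cases}
\partial_tn+u\cdot\nabla n=\Delta n-\nabla\cdot(n\nabla c),\\
\partial_tu+u\cdot\nabla u+\nabla p=\Delta u+n\nabla c,\qquad \nabla\cdot u=0,
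\end{cases}
\qquad \nabla c=\nabla c_n:=-\frac{x}{2\pi|x|^2}*n. \tag{1.1}
$$
Throughout, the data satisfy
$$0\le n_0\in L^1(\mathbb R^2),\qquad M:=\int n_0>0,\qquad u_0\in L^2(\mathbb R^2),\qquad \nabla\cdot u_0=0.$$
We write $(n,u)$ for the unique maximal mild solution and $T_*$ for its lifespan (see §2). The system, the mass and $\|u_0\|_2$ are invariant under
$$(n,u)\mapsto\big(\lambda^2n(\lambda^2t,\lambda x),\ \lambda u(\lambda^2t,\lambda x)\big).\tag{1.2}$$

The interaction energy, the free energies and the dissipation are
$$W[n]=\frac1{4\pi}\iint n(x)n(y)\log|x-y|,\qquad F[n]=\int n\log n+W[n],$$
$$E[n,u]=F[n]+\tfrac12\|u\|_2^2,\qquad D[n]=\int n|\nabla\log n-\nabla c_n|^2.$$

### Previous results

* **Gong and He [1]** proved global existence for $M<8\pi$ and $H^s$ data, $s\ge3$, with finite second moment. Their bound is $\|n\|_{H^s}+\|u\|_{H^s}\le C_\delta e^{\delta t}$ for every $\delta>0$, and they conjectured a uniform bound. They proved decay for $M<8\pi$, and blow-up for $M>8\pi$, only for radial solutions. In that case the fluid does not act on the density.
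* **Lai, Wei and Zhou [2]** proved global existence for $M\le8\pi$, assuming finite entropy, finite logarithmic moment and $u_0\in H^1$.
* **Wang, Wei and Zhang [3]** proved global existence for $M\le 8\pi$, $n_0\in L^1\cap L^\infty$ and $u_0\in H^1$. For $M<8\pi$ they obtained $\|n(t)\|_\infty\le\frac{8\pi}{8\pi-M}\|n_0\|_\infty$. Their bounds on the velocity grow with time.

Without fluid, Nagai [4] proved self-similar asymptotics for $M<8\pi$, and Wei [5] proved that solutions are global exactly when $M\le8\pi$. With a fluid, the virial identity contains the term $2\int n\,u\cdot x$, which has no sign. In related models, passive flows [6, 7] and active flows [8] do prevent supercritical blow-up. Gong and He raised the possibility that this also happens in (1.1).

To my knowledge, three questions were open for general nonradial data: uniform bounds for the full solution, its long-time behaviour, and whether supercritical solutions must blow up.

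### New results

For each $M\in(0,8\pi)$ there is a smooth, positive, radial function $N_M$ of mass $M$ such that
$$\nabla\log N_M=\nabla c_{N_M}-X;\tag{1.3}$$
see [9]. Put $n_M(t,x)=(2t)^{-1}N_M(x/\sqrt{2t})$. Then $(n_M,0)$ solves (1.1), because the radial field $n_M\nabla c_{n_M}$ is a gradient.

**Theorem 1.** *Let $M<8\pi$. Then $T_*=\infty$, and the following hold.*

*(a) For all $t>0$ and $1\le p\le\infty$ we have $\|n(t)\|_p\le\|n_M(t)\|_p$. For all $t>0$ and all integers $k\geq0$,*
$$t^{\frac{k+1}2}\|\nabla^kn(t)\|_2+t^{\frac k2}\|\nabla^ku(t)\|_2\le C(k,M,\|u_0\|_2).\tag{1.4}$$

*(b) For every integer $k\ge0$, as $t\to\infty$,*
$$\|n(t)-n_M(t)\|_1+t^{\frac{k+1}2}\|\nabla^k(n-n_M)(t)\|_2+t^{\frac k2}\|\nabla^ku(t)\|_2\longrightarrow0.$$

*(c) If also $n_0,u_0\in H^s$ with $s\ge3$, then $\|n(t)\|_{H^s}+\|u(t)\|_{H^s}$ is bounded on $[0,\infty)$ and tends to $0$.*

No moment condition is needed. Part (c) proves the conjecture of [1]. By (b), both the rates and the constants in the $L^p$ bounds of (a) are optimal.

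**Theorem 2.** *Let $M>8\pi$ and $\int n_0\log(2+|x|)<\infty$. Then, for every divergence-free $u_0\in L^2$,*
$$T_*<\infty,\qquad \limsup_{t\uparrow T_*}\|n(t)\|_\infty=\infty.$$
*More precisely, with $\beta=\frac{8\pi}{M(M-8\pi)}$,*
$$T_*-t\le C(M)\,e^{\beta E[n(t),u(t)]}<\infty\qquad(0<t<T_*).$$

Applying the result of [2] for $M=8\pi$ from a positive time gives the full dichotomy.

**Corollary.** *If $\int n_0\log(2+|x|)<\infty$, the solution is global if and only if $M\le8\pi$.*

Theorem 2 rests on the following scale-invariant inequality.

**Theorem 3.** *For each $M>8\pi$ there is $\kappa(M)>0$ such that*
$$D[n]\ge\kappa(M)\,e^{-\beta F[n]}$$
*for every positive bounded $n\in C^1(\mathbb R^2)$ with mass $M$ and $\int n\log(2+|x|)<\infty$.*

We do not remove the logarithmic moment from Theorem 2, where it makes the free energy finite. We also do not study the asymptotics at $M=8\pi$.

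### Methods and credit

The main new tool for Theorem 1 is a Lyapunov functional in self-similar variables that contains no confining potential (Proposition 4.1). The unsigned virial term therefore does not appear in its derivative.

The other tools have precedents. Symmetrization for Keller–Segel on the whole space goes back to [10]. Comparison with $n_M$ followed by rescaling is the strategy of [4]. That incompressible advection does not affect the symmetrized inequality is the key observation of [3]; see also [11]. We use Schonbek's Fourier splitting [12]. Rigidity from symmetrization and the second moment was used for Navier–Stokes in [13].

Deducing blow-up from an energy–dissipation inequality is Winkler's method [14]. For radial functions in a disc, Mizoguchi and Winkler [15] split off a core of mass $8\pi$, and Mao, Liu and Li [16] obtained a logarithmic inequality. Theorem 3 needs no symmetry. It also gives a positive lower bound on $D$ at every energy level, which is why no low-energy assumption appears in Theorem 2.

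## 2. Preliminaries

We use the standard bounds
$$\|\nabla c_n\|_4\le C\|n\|_{4/3},\qquad \|\nabla c_n\|_\infty\le C\|n\|_1^{1/2}\|n\|_\infty^{1/2},\qquad \|\nabla^{k+2}c_n\|_2\le C\|\nabla^kn\|_2.\tag{2.1}$$
Let $\mathbb P$ be the Leray projection. Then $\mathbb P(n\nabla c)=-\mathbb P\nabla\cdot(\nabla c\otimes\nabla c)$.

A solution is called *regular* on an open time interval if $n\ge0$ has constant mass $M$ and $n,u$ are $C^1$ in time with values in every $H^k$.

**Local theory** [2, §3]. There is a unique maximal mild solution $(n,u)\in C([0,T_*);L^1\times L^2)$, with $t^{1/4}(\|n\|_{4/3}+\|u\|_4)$ bounded near $t=0$. It is regular on $(0,T_*)$, and $n>0$ there. It satisfies
$$u(t)=e^{t\Delta}u_0-\int_0^te^{(t-s)\Delta}\mathbb P\nabla\cdot(u\otimes u+\nabla c\otimes\nabla c)\,ds.\tag{2.2}$$
If $\int n\log(2+|x|)$ is initially finite, it stays locally bounded in time. The contraction argument bounds the lifespan from below in terms of $\|n_0\|_{4/3}+\|u_0\|_4$. For $H^s$ data with $s\geq 3$, the $H^s$ norm is bounded for a short time [1, Theorem 3].

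**Lemma 2.1 (smoothing).** *Suppose a regular solution satisfies $M+\|n\|_\infty+\|u\|_2\le K$ on $[0,1]$. Then $\|n(1)\|_{H^k}+\|u(1)\|_{H^k}\le C(k,K)$ for all $k$.*

*Proof.* Let $Y_k=\|n\|_{H^k}^2+\|u\|_{H^k}^2$. By (2.1), $\|\nabla c\|_\infty$ and $\|n\nabla c\|_2$ are bounded. The $L^2$ energy identities give $\int_0^1Y_1\le C$.

Start the enstrophy inequality
$$\tfrac d{dt}\|\nabla u\|_2^2+\|\nabla^2u\|_2^2\le\|n\nabla c\|_2^2$$
at a time in $(0,\frac12)$ where $Y_1\le C$. This gives $\int_{1/2}^1\|u\|_\infty^2\le C$.

For $k\ge1$, the Sobolev product estimates and (2.1) give
$$Y_k'+Y_{k+1}\le C_k(1+\|u\|_\infty^2)Y_k.$$
Suppose $\int_{1-2^{-k}}^1Y_k$ is bounded. Apply Gronwall's lemma from a time in $(1-2^{-k},1-2^{-k-1})$ where $Y_k$ is bounded. This bounds $Y_k(1)+\int_{1-2^{-k-1}}^1Y_{k+1}$, and the lemma follows by induction. ∎

Suppose $T_*<\infty$ and $\|n\|_\infty$ is bounded near $T_*$. Then so is $\|u\|_2$, since $\frac d{dt}\|u\|_2\le\|n\nabla c\|_2$. Lemma 2.1, rescaled, and the local theory then extend the solution. Hence
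$$T_*<\infty\ \Longrightarrow\ \limsup_{t\uparrow T_*}\|n(t)\|_\infty=\infty.\tag{2.3}$$

**Lemma 2.2 (identities).** *Let $(n,u)$ be regular. If $\Psi\in C^2[0,\infty)$ and $\Psi(0)=0$, then*
$$\frac d{dt}\int\Psi(n)=-\int\Psi''(n)|\nabla n|^2+\int n\big(n\Psi'(n)-\Psi(n)\big).\tag{2.4}$$
*If the logarithmic moment is locally bounded in time, then*
$$\frac d{dt}\Big(W[n]+\frac12\|u\|_2^2\Big)=\int n^2-\int n|\nabla c|^2-\|\nabla u\|_2^2.\tag{2.5}$$
*If moreover $n>0$, then $E$ is finite and locally absolutely continuous, and*
$$E'=-D[n]-\|\nabla u\|_2^2\quad\text{a.e.}\tag{2.6}$$

*Proof.* For (2.4), mass conservation lets us assume $\Psi'(0)=0$. Then integrate by parts, using $\nabla\cdot(u+\nabla c)=-n$.

For (2.5), take a smooth function $0\le\chi\le1$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Set
$$K_R(z)=-\frac1{2\pi}\int_{|z|}^\infty\chi(r/R)\frac{dr}r,\qquad c_R=-K_R*n.$$
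Since $K_R\in L^1$,
$$\frac d{dt}\,\frac12\iint K_R(x-y)n(x)n(y)=-\int n\Delta c_R-\int n(u+\nabla c)\cdot\nabla c_R.$$
We have $\|\nabla c_R-\nabla c\|_\infty\le CM/R$ and $\|\Delta c_R+n\|_\infty\le CM/R^2$. After subtracting its value at $|z|=1$, the kernel $K_R$ converges to $\frac1{2\pi}\log|z|$ and is dominated by $|\log|z||$. Integrate in time and let $R\to\infty$ to get
$$W'=\int n^2-\int n|\nabla c|^2-\int nu\cdot\nabla c.$$
Adding the kinetic energy identity gives (2.5).

For (2.6), recall the elementary inequality
$$z\log z+z\phi\ge-e^{-\phi}\qquad(z\ge0,\ \phi\in\mathbb R).\tag{2.7}$$
With $\phi=3\log(2+|x|)$ it shows that $n\log n\in L^1$. Use (2.4) with $\Psi(z)=z\log(z+\varepsilon)$. As $\varepsilon\downarrow0$,
$$\Psi\downarrow z\log z,\qquad \Psi''\uparrow1/z,\qquad z\Psi'-\Psi\uparrow z.$$
Monotone convergence gives $\frac d{dt}\int n\log n=-\int|\nabla n|^2/n+\int n^2$ in integrated form. Add (2.5) and use $\int\nabla n\cdot\nabla c=\int n^2$. ∎

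## 3. Subcritical mass: scale-invariant bounds

In §§3–4 we assume $M<8\pi$. We use the self-similar variables
$$\tau=\tfrac12\log(2t),\qquad X=x/\sqrt{2t},\qquad N=2t\,n,\qquad U=\sqrt{2t}\,u.$$
Note that $\|U\|_2=\|u\|_2$.

Let $a=N_M(0)$, and let $\mu(s)$ be the mass of $N_M$ in the centred disc of area $s=\pi r^2$. Then $\mu'(s)=N_M(r)$, and (1.3) reads
$$-\partial_r\log N_M=r+\frac{\mu}{2\pi r},\qquad\text{that is,}\qquad 4\pi s\mu''+(\mu+2s)\mu'=0.\tag{3.1}$$
In particular,
$$\mu''<0,\qquad N_M\le ae^{-r^2/2},\qquad 0\le-\partial_rN_M\le a(1+\tfrac a2)r.$$
Symmetrizing the double integral gives $\int N_MX\cdot\nabla c_{N_M}=-M^2/4\pi$. Multiplying (1.3) by $N_MX$ and integrating therefore yields
$$V_M:=\int N_M|X|^2=2M-\frac{M^2}{4\pi}.$$

### 3.1 Comparison with the self-similar solution

**Lemma 3.1.** *Let $(n,u)$ be regular on $(0,T)$. Let*
$$m(s,t)=\sup_{|\Omega|=s}\int_\Omega n(t)=\int_0^sn^*(\sigma,t)\,d\sigma,$$
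*where $n^*$ is the decreasing rearrangement. Then $m(s,t)\le\mu(s/2t)$.*

*Proof.* Fix $0<t_0<T'<T$ and $\delta>0$. Put
$$\theta=t-t_0+\delta,\qquad \bar m(s,t)=\mu(s/2\theta),\qquad z=m-\bar m.$$
By (3.1),
$$\bar m_t=4\pi s\bar m_{ss}+\bar m\bar m_s,\qquad 0<\bar m_s\le \frac a{2\theta}.$$
The function $\theta^{-a}z$ is continuous on $[0,\infty)\times[t_0,T']$ and vanishes at $s=0$. Its positive part tends to $0$ uniformly as $s\to\infty$. So if its supremum is positive, it is attained at some $(s_1,t_1)$ with $s_1>0$. We claim that $t_1=t_0$.

Suppose $t_1>t_0$, and work at time $t_1$. Put $\varphi=\bar m(\cdot,t_1)$ and $k=\varphi'(s_1)>0$. Since $n$ is continuous and vanishes at infinity, $n^*$ is continuous. Hence $n^*(s_1)=k$.

The function $m-\varphi$ is maximal at $s_1$, and $\varphi$ is strictly concave. So $m$ is not affine on either side of $s_1$. It follows that $|\{n=k\}|=0$, and that the bounded set $\Omega=\{n>k\}$ has area $s_1$.

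Let $J(h)=-\int_{\{n>h\}}\Delta n$. This function is continuous at $h=k$. By Sard's theorem it equals $\int_{\{n=h\}}|\nabla n|$ for a.e. $h>0$. For $0<h<k$, the coarea formula, the isoperimetric inequality and Cauchy–Schwarz give
$$4\pi s_1(k-h)^2\le\Big(\int_{\{h<n\le k\}}|\nabla n|\Big)^2\le|\{h<n\le k\}|\int_h^kJ.$$
By maximality there are $\sigma_j\downarrow s_1$ with $h_j:=n^*(\sigma_j)\le\varphi'(\sigma_j)$. Also $|\{h_j<n\le k\}|\le \sigma_j-s_1$. Therefore
$$4\pi s_1\frac{\varphi'(s_1)-\varphi'(\sigma_j)}{\sigma_j-s_1}\le\frac1{k-h_j}\int_{h_j}^kJ.$$
In the limit, $\int_\Omega\Delta n\le4\pi s_1\varphi''(s_1)$.

Let $b=u+\nabla c$. The field $(n-k)_+b$ is Lipschitz with compact support, so
$$-\int_\Omega\nabla\cdot(nb)=-k\int_\Omega\nabla\cdot b=k\,m(s_1,t_1).$$
Consequently $\int_\Omega\partial_tn-\bar m_t\le kz$ at $(s_1,t_1)$.

On the other hand, $t\mapsto\theta^{-a}\big(\int_\Omega n(t)-\bar m(s_1,t)\big)$ attains its maximum over $[t_0,t_1]$ at $t_1$. This gives $\int_\Omega\partial_tn-\bar m_t\ge az/\theta$. Since $z>0$ and $k\le a/2\theta$, we have a contradiction, and the claim follows.

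Let $K=\|n(t_0)\|_\infty$. Then $m(s,t_0)\le\min(M,Ks)$. By concavity of $\mu$ and Gaussian decay of $N_M$,
$$z(s,t_0)\le M-\mu\Big(\frac M{2K\delta}\Big)\le Ce^{-\eta/\delta},$$
with $C,\eta>0$ independent of $\delta$. By the claim, $z\le C(\theta/\delta)^ae^{-\eta/\delta}$ on $[t_0,T']$. Let $\delta\to0$ and then $t_0\to0$. ∎

Lemma 3.1 implies that, at every time,
$$N\le a,\qquad\int_{|X|<r}N\le\int_{|X|<r}N_M,\qquad\int\Gamma(N)\le\int\Gamma(N_M).\tag{3.2}$$
Here $\Gamma\in C^1[0,a]$ is any convex function with $\Gamma(0)=\Gamma'(0)=0$. The last inequality follows from
$$\Gamma(k)=\int_0^a(k-h)_+\,d\Gamma'(h),\qquad \int(N-h)_+=\sup_s\Big(\int_0^sN^*-hs\Big).$$

### 3.2 The kinetic energy

Set
$$G=\nabla c_n\otimes\nabla c_n-\nabla c_{n_M}\otimes\nabla c_{n_M},\qquad g(t)=t^{1/2}\|G(t)\|_2.$$
The operator $\mathbb P\nabla\cdot$ annihilates the second tensor. So $G$ may replace $\nabla c\otimes\nabla c$ in the fluid equation and in (2.2). By (2.1) and (3.2),
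$$g(t)\le C(M)\|N(\tau)-N_M\|_{4/3}\le C(M).\tag{3.3}$$

**Lemma 3.2.** *Let $(n,u)$ be regular on $(0,\infty)$ and satisfy (2.2). Suppose $y(t)=\|u(t)\|_2^2$ is bounded near $t=0$.*

*(i) With $\gamma=\sup_{(0,T]}g$ and an absolute constant $C$,*
$$\sup_{(0,T]}y\le C(\|u_0\|_2^2+\gamma^2+\gamma^4).$$

*(ii) If $g(t)\to0$ as $t\to\infty$, then $y(t)\to0$ as $t\to\infty$.*

*Proof.* We have
$$y'=-2\|\nabla u\|_2^2+2\int G:\nabla u\le-\|\nabla u\|_2^2+\frac{g^2}t.$$
Fix $\delta>0$. Let $h(t)$ be the $L^2$ norm of the part of $u(t)$ with frequencies $|\xi|^2\le\delta/t$. By Plancherel, $ty'+\delta y\le g^2+\delta h^2$. Since $t^\delta y\to0$ as $t\to0$, integration gives
$$y(t)\le\int_0^1\sigma^{\delta-1}(g^2+\delta h^2)(\sigma t)\,d\sigma.\tag{3.4}$$

Restricted to $|\xi|^2\le\delta/t$, the operator $e^{(t-s)\Delta}\mathbb P\nabla\cdot$ maps $L^1$ to $L^2$ with norm at most $C\delta/t$. On $L^2$ its norm is at most $C(t-s)^{-1/2}$. In (2.2), use the first bound for $u\otimes u$ and the second for $G$:
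$$h(t)\le\|e^{t\Delta}u_0\|_2+C\int_0^1\frac{g(\sigma t)}{\sqrt{\sigma(1-\sigma)}}\,d\sigma+C\delta\int_0^1y(\sigma t)\,d\sigma.\tag{3.5}$$

Let $Y=\sup_{(0,T]}y$, which is finite. By (3.4) and (3.5), for every $\delta>0$,
$$Y\le\gamma^2/\delta+C_0(\|u_0\|_2^2+\gamma^2+\delta^2Y^2).$$
If $Y>0$, choose $\delta=(2C_0Y)^{-1/2}$. Then
$$Y/2\le\gamma^2\sqrt{2C_0Y}+C_0(\|u_0\|_2^2+\gamma^2),$$
which proves (i).

For (ii), the number $Y_\infty=\limsup_{t\to\infty}y$ is finite by (i) and (3.3). Taking upper limits in (3.5) and (3.4) gives $Y_\infty\le C\delta^2Y_\infty^2$ for every $\delta>0$. Hence $Y_\infty=0$. ∎

**Proof of Theorem 1(a).** The $L^p$ bounds follow from (3.2), and then $T_*=\infty$ by (2.3). Lemma 3.2(i) and (3.3) bound $\|u(t)\|_2$ in terms of $M$ and $\|u_0\|_2$.

Given $t>0$, rescale by (1.2) with $\lambda^2=t/2$. On the time interval $[1,2]$ the rescaled density is at most $a/2$. Lemma 2.1 on this interval gives (1.4). ∎

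## 4. Subcritical mass: convergence

### 4.1 A Lyapunov functional without confinement

The map $s\mapsto\mu'(s)$ is a decreasing diffeomorphism from $(0,\infty)$ onto $(0,a)$. Define $q$ on $(0,a)$ by
$$q(\mu'(s))=\frac{\mu(s)}{\mu(s)+2s}.$$
Extend it continuously by $q(0)=0$ and by $q=a/(a+2)$ on $[a,\infty)$. By (3.1),
$$q(N_M)\nabla N_M=N_M\nabla c_{N_M}.\tag{4.1}$$
Since $\mu$ is concave, $\mu(s)/s$ is decreasing and is at least $\mu'(s)$. Hence
$$q'(k)\ge0,\qquad q(k)\ge\frac k{k+2}\qquad(0<k<a).\tag{4.2}$$
Also, by (3.1) and $\mu\le\min(as,M)$,
$$\int_0^a\frac{q(k)^2}k\,dk=\int_0^\infty\frac{\mu^2}{4\pi s(\mu+2s)}\,ds<\infty.$$
We can therefore define
$$\Psi(k)=\int_0^k(k-h)\frac{q(h)^2}h\,dh,\qquad L[N,U]=\int\Psi(N)+W[N]+\frac12\|U\|_2^2.$$
The function $\Psi$ is nonnegative and Lipschitz on $[0,a]$.

**Proposition 4.1.** *Let $(n,u)$ be regular on $(0,\infty)$, with locally bounded logarithmic moment. Then for $\tau_1<\tau_2$,*
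$$L(\tau_2)+\int_{\tau_1}^{\tau_2}\|\nabla U\|_2^2\,d\tau\le L(\tau_1).$$

*Proof.* Let $Q_j(k)=\int_0^kq(h)^j\,dh$ for $j=1,2$, so that $k\Psi'-\Psi=Q_2$. Put
$$\Gamma(k)=k^2+(k+2)Q_2(k)-2kQ_1(k).$$

*Step 1: the derivative of $L$.* First replace $q$, in all these definitions, by a continuous function $0\le q_\varepsilon\le q$ that vanishes near $0$ and equals $q$ on $[\varepsilon,\infty)$. Then $\Psi\in C^2[0,\infty)$. We have
$$\int\Psi(N)\,dX=\frac1{2t}\int\Psi(2tn)\,dx,\qquad W[N]=W[n]-\frac{M^2}{4\pi}\tau,\qquad \frac d{d\tau}=2t\frac d{dt}.$$
So (2.4) and (2.5) give
$$\frac{dL}{d\tau}+\|\nabla U\|_2^2=-\int \frac{q_\varepsilon(N)^2|\nabla N|^2}N-\int N|\nabla c_N|^2+\int\big(N^2+(N+2)Q_2(N)\big)-\frac{M^2}{4\pi}.$$
The first two terms on the right sum to at most
$$-2\int q_\varepsilon(N)\nabla N\cdot\nabla c_N=-2\int NQ_1(N).$$
Integrate in $\tau$ and let $\varepsilon\to0$. The remaining integrands that depend on $\varepsilon$ are bounded by $CN$, so dominated convergence applies. For the original $q$ we obtain
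$$L(\tau_2)-L(\tau_1)+\int_{\tau_1}^{\tau_2}\|\nabla U\|_2^2\,d\tau\le\int_{\tau_1}^{\tau_2}\Big(\int\Gamma(N)-\frac{M^2}{4\pi}\Big)d\tau.\tag{4.3}$$

*Step 2: $\Gamma$ is convex.* We have $\Gamma\in C^1[0,a]$ and $\Gamma(0)=\Gamma'(0)=0$. On $(0,a)$, direct differentiation and (4.2) give
$$\Gamma''=2(1-q)^2+2q'\big((k+2)q-k\big)\ge0.$$
By (3.2), $\int\Gamma(N)\le\int\Gamma(N_M)$.

*Step 3: the value at $N_M$.* Let $I=\int N_M|\nabla c_{N_M}|^2$. By (1.3), $-\Delta\log N_M=N_M+2$. Integrating by parts and using (4.1) and (1.3), we find
$$\int(N_M+2)Q_2(N_M)=\int \frac{q(N_M)^2|\nabla N_M|^2}{N_M}=I,$$
$$\int N_MQ_1(N_M)=\int q(N_M)\nabla N_M\cdot\nabla c_{N_M}=I,$$
$$\int N_M^2=\int\nabla N_M\cdot\nabla c_{N_M}=I+\frac{M^2}{4\pi}.$$
Thus $\int\Gamma(N_M)=M^2/4\pi$, and the right side of (4.3) is nonpositive. ∎

### 4.2 A Liouville theorem

**Proposition 4.2.** *Let $(n,u)$ be regular on $(0,\infty)$. Suppose it satisfies bounds of the form (1.4), the bound $\int n|x|^2\le Ct$ for all $t>0$, and (2.2) with $u_0=0$. Then $(n,u)=(n_M,0)$.*

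*Proof.* By assumption, $V(\tau)=\int N|X|^2$ and all $H^k$ norms of $N$ and $U$ are bounded for $\tau\in\mathbb R$. Hence $L$ is bounded. Proposition 4.1 then gives $\int_{\mathbb R}\|\nabla U\|_2^2\,d\tau<\infty$.

By (1.4) and the fluid equation, $\|\nabla\partial_tu\|_2\le Ct^{-3/2}$. So $\|\nabla U\|_2^2=2t\|\nabla u\|_2^2$ is Lipschitz in $\tau$, and it tends to $0$ as $\tau\to\pm\infty$. Interpolation with the $H^3$ bound gives $\|U\|_\infty\to0$ as $\tau\to\pm\infty$.

Testing the density equation with cut-offs of $|x|^2$ gives the virial identity
$$\frac d{dt}\int n|x|^2=4M-\frac{M^2}{2\pi}+2\int nu\cdot x.$$
In self-similar variables it reads $V'=2(V_M-V)+2\int NU\cdot X$. Since $V$ is bounded on $\mathbb R$,
$$|V(\tau)-V_M|\le C\int_{-\infty}^\tau e^{-2(\tau-\sigma)}\|U(\sigma)\|_\infty\,d\sigma.\tag{4.4}$$

By (3.2) we have $\|N\|_2\le\|N_M\|_2$ and $d(r):=\int_{|X|<r}(N_M-N)\ge0$. Also $\int_0^\infty2r\,d(r)\,dr=V-V_M$. Therefore
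$$\|N-N_M\|_2^2\le2\int N_M(N_M-N)=2\int_0^\infty(-\partial_rN_M)\,d(r)\,dr\le a\big(1+\tfrac a2\big)(V-V_M).\tag{4.5}$$

By (4.4) and (4.5), $N\to N_M$ in $L^2$ as $\tau\to\pm\infty$. Since $V$ is bounded, the convergence also holds in $L^1((1+|X|)dX)$. It follows that
$$\int\Psi(N)+W[N]\longrightarrow\int\Psi(N_M)+W[N_M]\qquad(\tau\to\pm\infty).$$

By (3.3), $g(t)\to0$ both as $t\to0$ and as $t\to\infty$. Lemma 3.2(i) with $u_0=0$ gives $\|U\|_2\to0$ as $\tau\to-\infty$. Lemma 3.2(ii) gives the same as $\tau\to+\infty$.

Thus $L$ has the same limit at both ends. Proposition 4.1 forces $\nabla U\equiv0$, so $U\equiv0$. Now (4.4) and (4.5) give $N\equiv N_M$. ∎

### 4.3 Proof of Theorem 1(b) and (c)

*Step 1: tightness.* We claim there is $K'$ such that, for every $\rho>0$,
$$\limsup_{t\to\infty}\int n(t,x)\min\{|x|^2/t,\rho^2\}\,dx\le K'.\tag{4.6}$$
By part (a), $b=u+\nabla c$ satisfies $\|b(t)\|_\infty\le Kt^{-1/2}$, and its spatial derivatives are bounded for $t\ge1$.

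Given $\varepsilon>0$, choose $R$ with $\int_{|x|>R}n(1)\le\varepsilon$. Let $w$ solve the linear equation $\partial_tw=\Delta w-\nabla\cdot(wb)$ for $t>1$, with $w(1)=n(1)\mathbf 1_{|x|\le R}$. By linear parabolic theory, $0\le w\le n$ and $\int(n-w)\le\varepsilon$, and $w$ has Gaussian decay on bounded time intervals. Its second moment $v$ satisfies
$$v'\le4M+2K\sqrt{Mv/t}\le4M+2K^2M+\frac v{2t}.$$
Hence $v(t)\le t^{1/2}v(1)+K't$, where $K'=8M+4K^2M$. The left side of (4.6) is therefore at most $K'+\varepsilon\rho^2$. Let $\varepsilon\to0$.

*Step 2: passage to the limit.* Let $\lambda_j\to\infty$, and let $(n_j,u_j)$ be the rescalings (1.2). They satisfy (1.4) uniformly. By the equations, their time derivatives are bounded in every $H^k$, locally uniformly in $t>0$. A subsequence therefore converges, with all spatial derivatives, locally uniformly on $(0,\infty)\times\mathbb R^2$. The limit $(\bar n,\bar u)$ satisfies (1.4) and is locally Lipschitz in time with values in every $H^k$.

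By (4.6), for each $t>0$ we have $n_j(t)\to\bar n(t)$ in $L^1$, and
$$\int\bar n(t)=M,\qquad \int\bar n(t)|x|^2\le K't.$$
Hence $\nabla c_{n_j}(t)\to\nabla c_{\bar n}(t)$ in $L^4\cap L^\infty$.

The tensors $u_j\otimes u_j+\nabla c_{n_j}\otimes\nabla c_{n_j}$ are bounded in $L^2$ by $Ct^{-1/2}$. For each $t$ they converge weakly in $L^2$ to the corresponding tensor of the limit. Moreover,
$$\|e^{t\Delta}u_j(0)\|_2=\|e^{\lambda_j^2t\Delta}u_0\|_2\to0.$$
By dominated convergence, $(\bar n,\bar u)$ solves (1.1) and satisfies (2.2) with zero datum. The equations show that it is $C^1$ in time with values in every $H^k$, so it is regular. Proposition 4.2 gives $\bar n=n_M$.

*Step 3: conclusion.* We have $n_j(\frac12)=N(\log\lambda_j)$, and the sequence $\lambda_j$ was arbitrary. So $N(\tau)\to N_M$ in $L^1$ as $\tau\to\infty$, and hence also in $L^{4/3}$. By (3.3) and Lemma 3.2(ii), $\|U(\tau)\|_2\to0$.

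Interpolating with (1.4), we get $(N,U)\to(N_M,0)$ in every $H^k$. This is (b). Part (c) follows from (a), (b) and the short-time $H^s$ bound. ∎

## 5. Supercritical mass

Let $M>8\pi$, and put
$$f(m)=\frac{m(m-8\pi)}{4\pi},\qquad\text{so that }\beta=\frac2{f(M)}.$$

### 5.1 Proof of Theorem 3

For $n_\lambda(x)=\lambda^2n(\lambda x)$ we have
$$F[n_\lambda]=F[n]-f(M)\log\lambda,\qquad D[n_\lambda]=\lambda^2D[n].$$
It therefore suffices to prove
$$D[n]\le1\ \Longrightarrow\ F[n]\ge-C(M).\tag{5.1}$$
Indeed, letting $\lambda\to\infty$ in (5.1) rules out $D[n]=0$. If $0<D[n]<\infty$, the choice $\lambda=D[n]^{-1/2}$ gives $F[n]+\beta^{-1}\log D[n]\ge-C(M)$, which is the theorem.

Assume from now on that $D[n]\le1$, and write $m(x,r)=\int_{B(x,r)}n$.

**Step 1: at most small scales, the local mass is close to $0$ or $8\pi$.** We claim that for every $x$,
$$\int_0^1|f(m(x,r))|\,\frac{dr}r\le\Lambda:=\sqrt M+\frac{M^2}{4\pi}.\tag{5.2}$$

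Translate so that $x=0$, and let
$$\Phi(y)=y\min\{1,r^2/|y|^2\}.$$
This field is Lipschitz, with $|\Phi|\le r$ and $\nabla\cdot\Phi=2\cdot\mathbf 1_{B(0,r)}$.

By Cauchy–Schwarz, $\|\nabla n-n\nabla c\|_1\le\sqrt M$. In particular $\nabla n\in L^1$. Integration by parts and symmetrization give
$$\int(\nabla n-n\nabla c)\cdot\Phi=-2m(0,r)+\frac1{4\pi}\iint n(y)n(z)H(y,z),$$
where
$$H(y,z)=\frac{(y-z)\cdot(\Phi(y)-\Phi(z))}{|y-z|^2}.$$

By symmetry, consider $|z|\le|y|$. If $|y|<r$, then $H=1$. If $|y|\ge r$, then $|H|\le r/|y|$, as the following two cases show.

* For $|z|\ge r$, we have $|\Phi(y)-\Phi(z)|=\dfrac{r^2|y-z|}{|y||z|}\le\dfrac r{|y|}|y-z|$.
* For $|z|<r$, we have
$$\frac{r^2}{|y|^2}|y-z|^2-|\Phi(y)-z|^2=(r^2-|z|^2)\Big(1-\frac{r^2}{|y|^2}\Big)\ge0.$$

Writing $R=\max(|y|,|z|)$, we obtain
$$|f(m(0,r))|\le r\sqrt M+\frac1{4\pi}\iint n(y)n(z)\,\frac rR\,\mathbf 1_{r\le R}.$$
Integrating against $dr/r$ over $(0,1)$ proves (5.2).

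Set $\delta=e^{-\Lambda}/10$. The function $m(x,\cdot)$ is increasing, and $f(m)>1$ for $m\ge9\pi$. So (5.2) implies
$$m(x,10\delta)\le9\pi\quad\text{for all }x.\tag{5.3}$$

**Step 2: selection of cores.** Define $\rho(x)>0$ by $m(x,\rho(x))=6\pi$. The function $\rho$ is $1$-Lipschitz. The set $Z=\{\rho\le\delta\}$ is compact, possibly empty.

Let $x,x'\in Z$ with $|x-x'|\le9\delta$. The balls $B(x,\rho(x))$ and $B(x',\rho(x'))$ lie in $B(x,10\delta)$, and each has mass $6\pi$. By (5.3) they intersect, so
$$|x-x'|\le\rho(x)+\rho(x')\le2\delta.\tag{5.4}$$
Thus $Z$ splits into finitely many compact sets $Z_i$, each of diameter at most $2\delta$, with mutual distances greater than $9\delta$.

Let $x_i$ minimize $\rho$ on $Z_i$. Let $r_i$ be the largest $r\le3\delta$ with $m(x_i,r)\le8\pi$. Define
$$\nu_i=n\mathbf 1_{B(x_i,r_i)},\qquad \nu=n-\sum_i\nu_i.$$
The mass $M_i$ of $\nu_i$ lies in $[6\pi,8\pi]$, and the balls $B(x_i,r_i)$ are more than $3\delta$ apart. By the choice of $r_i$,
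$$\int_{B(x_i,r)}\nu\le(m(x_i,r)-8\pi)_+\le\tfrac12|f(m(x_i,r))|\qquad(r\le3\delta).\tag{5.5}$$

**Step 3: the remainder has bounded local potential.** Fix $x\in\mathbb R^2$ and $r\le\delta$.

* If $r\le\rho(x)$, then $m(x,r)\le6\pi$. Hence $\int_{B(x,r)}\nu\le m(x,r)\le2|f(m(x,r))|$.
* If $r>\rho(x)$, then $x\in Z_i$ for an index $i$ depending only on $x$. By (5.4) and the minimality of $\rho(x_i)$, we have $|x-x_i|\le2r$. So $B(x,r)\subset B(x_i,3r)$, and (5.5) gives $\int_{B(x,r)}\nu\le\frac12|f(m(x_i,3r))|$.

Applying (5.2) at $x$ and at $x_i$, we get
$$\int\nu(y)\log^+\frac\delta{|x-y|}\,dy=\int_0^\delta\Big(\int_{B(x,r)}\nu\Big)\frac{dr}r\le3\Lambda.\tag{5.6}$$

**Step 4: the lower bound for $F$.** Write $\log|x-y|=\log\delta+\ell^+-\ell^-$, where
$$\ell^+=\log^+\frac{|x-y|}\delta,\qquad \ell^-=\log^+\frac\delta{|x-y|}.$$
Distinct cores do not interact through $\ell^-$. So (5.6) gives
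$$\iint n(x)n(y)\,\ell^-\le\sum_i\iint\nu_i(x)\nu_i(y)\,\ell^-+6M\Lambda.$$
The functions $\nu_i$ and $\nu$ live on disjoint sets, so the entropy splits exactly. Hence
$$
\begin{aligned}
F[n]\ge{}&\frac{M^2}{4\pi}\log\delta-\frac{3M\Lambda}{2\pi}
+\sum_i\Big[\int\nu_i\log\nu_i-\frac1{4\pi}\iint\nu_i(x)\nu_i(y)\,\ell^-\Big]\\
&+\Big[\int\nu\log\nu+\frac1{4\pi}\iint n(x)n(y)\,\ell^+\Big].
\end{aligned}
$$

Within one core, $|x-y|\le6\delta<1$, so $0\le\ell^-\le-\log|x-y|$. Also $\frac1{4\pi}\le\frac2{M_i}$. The $i$-th bracket is therefore at least
$$\int\nu_i\log\nu_i+\frac2{M_i}\iint\nu_i(x)\nu_i(y)\log|x-y|\ \ge\ M_i\log\frac{M_i}{e\pi}\ \ge0.$$
The first inequality here is the sharp logarithmic Hardy–Littlewood–Sobolev inequality [17], applied to the bounded, compactly supported density $\nu_i$.

For the last bracket, put $p=M/4\pi$. Since $M>8\pi$, we have $p>2$. For each fixed $y$, inequality (2.7) and $\nu\le n$ give
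$$\int\nu\log\nu+p\int n(x)\,\ell^+\,dx\ge-\int e^{-p\ell^+}dx=-\frac{\pi\delta^2p}{p-2}.$$
Averaging against $n(y)\,dy/M$ shows that the last bracket obeys the same lower bound. Altogether,
$$F[n]\ge\frac{M^2}{4\pi}\log\delta-\frac{3M\Lambda}{2\pi}-\frac{\pi\delta^2M}{M-8\pi}.$$
The right side depends only on $M$. This proves (5.1). ∎

### 5.2 Proof of Theorem 2

By the local theory, Theorem 3 applies to $n(t)$ for every $t\in(0,T_*)$, and (2.6) holds. Since $F\le E$,
$$E'\le-D\le-\kappa e^{-\beta F}\le-\kappa e^{-\beta E}\quad\text{a.e. on }(0,T_*).$$
Thus $(e^{\beta E})'\le-\beta\kappa$. For $0<t<t'<T_*$ this gives
$$\beta\kappa\,(t'-t)\le e^{\beta E(t)}.$$
Letting $t'\uparrow T_*$ proves the lifespan bound, so $T_*<\infty$. The density is unbounded by (2.3). ∎
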